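# The exact growth condition for global stochastic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a stochastic differential equation on $\mathbb R^d$, $d\ge2$, with locally Lipschitz coefficients. At radius $r$, let $V$ bound the outward drift, $M$ the tangential drift, $S$ the diffusion coefficient, and $L\ge S/r$ the Lipschitz constant of the diffusion coefficient. For moderately varying bounds, we prove that all such equations have a global flow if and only if
$$\int^\infty \frac{dr}{V+SL+\sqrt{SLM}}=\infty .$$
No derivative of the drift enters. In particular, a globally Lipschitz diffusion coefficient and a drift of linear growth always give a global flow of homeomorphisms. This answers a question of Li and Scheutzow (2011). For additive noise, the critical growth of the tangential drift is cubic. The main tool is a Lyapunov function for the $n$-point motion whose bounds do not depend on $n$.

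## 1. Introduction

Let $b:\mathbb R^d\to\mathbb R^d$ and $\sigma:\mathbb R^d\to\mathbb R^{d\times m}$ be locally Lipschitz, and consider the Itô equation
$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t. \tag{1}$$
Matrices carry the Hilbert–Schmidt norm.

Truncating the coefficients gives Kunita's maximal flow $\varphi_t(x)$, defined for $t<\zeta(x)$ [K, §§4.5, 4.7]. Almost surely, its domain is open, it is jointly continuous, each $\varphi_t$ is injective, and every trajectory with $\zeta(x)<\infty$ is unbounded.

The equation is *complete* if $\zeta(x)=\infty$ a.s. for each $x$. It is *strongly complete*, or has a *global flow*, if a.s. $\zeta(x)=\infty$ for all $x$ simultaneously.

### 1.1 Previous results

**Moment methods.** Li [Li] and Fang, Imkeller and Zhang [FIZ] obtained global flows when the Lipschitz constants of $\sigma$ and $b$ at radius $r$ grow like $\sqrt{\log r}$ and $\log r$. Further criteria are in [Li, CHJ, SS]. Let $L$ be the Lipschitz constant of $\sigma$ and $K$ the one-sided Lipschitz constant of $b$ at radius $r$. By Scheutzow and Schulze [SS, Proposition 2.3], it suffices that $L^2+K=O(r^2)$ for bounded coefficients, and that $L^2+K=O(\log^2r)$ for coefficients of linear growth. Criteria of this kind restrict the derivative of the drift.

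**Pathwise methods.** These avoid that restriction but require more of $\sigma$. Riedel and Scheutzow [RS] allow a drift of linear growth when $\sigma$ and several of its derivatives are bounded. Li and Ying [LY] allow $\sigma\in C^3$, with $\sigma$, $D\sigma$ and $D^2\sigma$ of order $r^{1/2-\varepsilon}$. For additive noise and at most linear outward drift, tangential drift of order $r^2$ is allowed in [SS], and of order $r^{5/2-\varepsilon}$ in [LY].

**Counterexamples.** Li and Scheutzow [LS] constructed an equation with bounded smooth coefficients and no global flow. Their construction gives no rate for $L$. Chemnitz, Engel and Scheutzow [CES] found a sharp condition on the shear for a family of rotating planar Ornstein–Uhlenbeck processes. Their exploding examples have tangential drift growing faster than $r^5$.

The paper [LS] ends with the following problem, which these results do not settle:

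> It remains an open question whether an SDE with globally Lipschitz diffusion coefficients and a drift which is locally Lipschitz and of linear growth admits a global solution flow.

### 1.2 New results

Write $b_{\rm rad}=b\cdot x/|x|$ and $b_{\tan}=b-b_{\rm rad}\,x/|x|$. On the shell $\Sigma_R=\{R\le|x|\le2R\}$, consider the bounds
$$b_{\rm rad}\le V,\qquad |b_{\tan}|\le M,\qquad |\sigma|\le S,\qquad |\sigma(x)-\sigma(y)|\le L|x-y|. \tag{2}$$
We always take $V,M\ge0$, $S>0$ and $L\ge S/R$, enlarging $L$ if necessary. Inward drift is unrestricted. The *speed* associated with (2) is
$$v=V+SL+\sqrt{SLM}.$$

**Theorem 1.** Let $R>0$ and $R_j=2^jR$. Suppose that for each $j\ge0$, (2) holds on $\Sigma_{R_j}$ with constants $V_j,M_j,S_j,L_j$ and speed $v_j$. Put
$$Y_{R,T}=\sup\{|\varphi_t(x)|:\ |x|\le R,\ t\le T,\ t<\zeta(x)\}.$$
There is $c>0$, depending only on $d$, such that for all $T,\mu>0$ and $J\ge1$,
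$$\mathbb P(Y_{R,T}>R_J)\le e^{\mu T}\prod_{j=0}^{J-1}\Big(1+\frac{c\mu R_j}{v_j}\Big)^{-1}. \tag{3}$$
If $\sum_jR_j/v_j=\infty$, then (1) is strongly complete. If in addition $|b_{\rm rad}|\le V_j$ on each $\Sigma_{R_j}$, then a.s. every $\varphi_t$ is a homeomorphism of $\mathbb R^d$.

Call a Borel function $f:[1,\infty)\to[0,\infty)$ *moderate* if $f(s)\le Cf(r)$ whenever $1/2\le s/r\le2$, for some constant $C$. Let $V,M,S,L$ be moderate, with $S>0$ and $L\ge S/r$. Let $\mathcal C(V,M,S,L)$ be the class of equations (1), with any $m$, that satisfy (2) on $\Sigma_r$ for all large $r$, with bounds a constant multiple of $V(r),M(r),S(r),L(r)$.

**Theorem 2 (integral test).** Let $d\ge2$. Every equation in $\mathcal C(V,M,S,L)$ is strongly complete if and only if
$$\int_1^\infty\frac{dr}{V(r)+S(r)L(r)+\sqrt{S(r)L(r)M(r)}}=\infty. \tag{4}$$
If (4) fails, the class contains an equation with smooth coefficients for which $\inf_x\zeta(x)=0$ almost surely. Moreover:

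1. If $V=O(r)$, this equation can be chosen complete.
2. If $S=1$ and $L=1/r$, it can be chosen with $\sigma=I$ when $d=2$. The same holds for every $d\ge2$ when $V=O(r)$ and $M$ is nondecreasing.

Here are four special cases. Take $L\ge1$ in the first two rows and $M$ nondecreasing in the last.

| Class | Exact condition | Example |
|---|---|---|
| $b,\sigma$ bounded | $\int^\infty dr/L=\infty$ | $L=r\log^ar$ is allowed iff $a\le1$ |
| $b,\sigma$ of linear growth | $\int^\infty dr/(rL)=\infty$ | $L=\log^ar$ is allowed iff $a\le1$ |
| $\sigma$ Lipschitz, $b_{\rm rad}\le Cr$ | $\int^\infty dr/(r+\sqrt{rM})=\infty$ | $M=r\log^ar$ is allowed iff $a\le2$ |
| $\sigma=I$, $b_{\rm rad}\le Cr$ | $\int^\infty dr/(r+\sqrt{M/r})=\infty$ | $M=r^3\log^ar$ is allowed iff $a\le2$ |

The test is exact for classes of equations. An individual equation may be strongly complete for other reasons, such as a bound on $Db$.

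When (4) fails, the same speed determines, up to a constant factor, how much inward drift restores the flow.

**Theorem 3.** Let $V=0$, let $M,S,L$ be as above, and suppose that $rv(r)/(S(r)^2\log r)\to\infty$.

(a) There is a constant $C_d$ such that (1) is strongly complete whenever, for all large $r$, both (2) and $b_{\rm rad}\le-C_d\,v(r)$ hold on $\Sigma_r$.

(b) If $d\ge2$ and (4) fails, the counterexample in Theorem 2 can be chosen with $b_{\rm rad}(x)\le-c\,v(|x|)$ for some $c>0$ and all large $|x|$. This includes the planar example with additive noise.

For instance, take planar additive noise with $b_{\rm rad}\le-|x|^p$ and $|b_{\tan}|=O(|x|^q)$ at infinity, where $p>0$. A global flow exists if $q\le3$ or $q<2p+1$. It can fail to exist if $q>\max(3,2p+1)$.

**Corollary 4.**

(a) *(The Li–Scheutzow problem.)* Let $\sigma$ be globally Lipschitz and let $b$ be locally Lipschitz with $|b(x)|\le C_0(1+|x|)$. Then (1) has a global flow of homeomorphisms. For $R,p\ge1$,
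$$\mathbb E\,Y_{R,T}^p\le CR^p,$$
where $C$ depends only on $d,p,T,C_0,|\sigma(0)|$ and $\operatorname{Lip}\sigma$.

(b) Consider the Stratonovich equation $dX=A_0(X)\,dt+\sigma(X)\circ dW$ with $A_0\in C^1$ and $\sigma\in C^2$. Suppose that $|A_0|\le V$, $|\sigma|\le S$ and $|D\sigma|\le L$ at radius $r$, with $V,S,L$ moderate and $L\ge S/r$. If $\int^\infty dr/(V+SL)=\infty$, there is a global flow of homeomorphisms.

Theorem A of [FIZ] assumes $\sigma,D\sigma,D^2\sigma=O(\sqrt{\log r})$ and $A_0,DA_0=O(\log r)$. With the same bound on $\sigma$, part (b) allows $D\sigma=O(r\sqrt{\log r})$ and $A_0=O(r\log r)$, and assumes no bound on $D^2\sigma$ or $DA_0$.

### 1.3 Method

We use the scales
$$\ell=S/L,\qquad \delta=S^2/v,\qquad h=S^2/v^2 .$$
They satisfy
$$\delta\le\ell\le R,\qquad S\sqrt h=vh=\delta,\qquad L\sqrt h=\frac{\delta}{\ell}=\frac{SL}{v},\qquad \frac{Mh}{\ell}=\frac{SLM}{v^2}\le1. \tag{5}$$

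Heuristically, points at distance $\ell$ feel different noise. Drift or diffusion can separate points by $\ell$ in time $h$. Selecting the luckiest point then gains a distance $\delta$ in each period $h$, which gives speed $v$.

For the upper bound we use neither chaining nor estimates on the distance between trajectories. We apply Itô's formula to a weighted volume of a neighbourhood of $n$ trajectories. The difficult term comes from trajectories overtaking one another. One spatial integration by parts bounds it uniformly in $n$. The smooth maximum used below is the regularized maximum of complex analysis [D, Chapter I, §5]. Related bounds on the Hessian of a smoothed maximum occur in online learning [ALST].

The counterexamples combine oscillating noise, as in [LS], with shear, as in [CES]. The idea of repeatedly following the leader of two points comes from [CSS] and is also used in [CES].

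## 2. A maximal inequality uniform in the number of points

In Sections 2 and 3, $C$ and $c$ are positive constants depending only on $d$, unless stated otherwise.

**Lemma 5.** Let $\lambda\ge3$ and $a_*\le7$. For $1\le i\le n$, let $(X^i,U^i)$ be Itô processes in $\mathbb R^d\times\mathbb R$:
$$dX^i=b_i\,dt+\sigma_i\,dW,\qquad dU^i=a_i\,dt+\gamma_i\cdot dW,\qquad U^i_0\le0.$$
They need only be defined up to $\tau=\inf\{t:\max_iU^i_t=\lambda\}$. Call $i$ *active* when $U^i>0$. Suppose that before $\tau$, all active $i,j$ satisfy
$$|X^i|\le\lambda,\qquad a_i+|b_i|\le a_*,\qquad |\sigma_i|+|\gamma_i|\le7,$$
$$|\sigma_i-\sigma_j|+|\gamma_i-\gamma_j|\le7|X^i-X^j|.$$
Then there is $C_1=C_1(d)$ such that
$$\mathbb P(\tau\le T)\le C\lambda^de^{-\lambda}\,Te^{C_1T}.$$
If $a_*\le-C_1$, the factor $e^{C_1T}$ can be omitted.

**Proof.**

*Step 1: a smooth maximum.* Let $Z_1,\dots,Z_n$ be independent random variables with a common smooth density supported in $[0,1]$. For $s\in\mathbb R^n$, set
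$$\Gamma(s)=\mathbb E\max_i(s_i-Z_i).$$
This function is smooth, and $\max_i s_i-1\le\Gamma(s)\le\max_i s_i$.

The derivative $\pi_i=\partial_i\Gamma$ is the probability that the index $i$ attains the maximum. Thus $\pi_i\ge0$ and $\sum_i\pi_i=1$. For $j\ne i$, $\pi_i$ is nonincreasing in $s_j$, so $w_{ij}:=-\partial_i\partial_j\Gamma\ge0$. The rows of the Hessian sum to zero. Hence, for any vectors $\xi_i,\eta_i$,
$$\sum_{i,j}\partial_i\partial_j\Gamma\;\xi_i\cdot\eta_j=\sum_{i<j}w_{ij}\,(\xi_i-\xi_j)\cdot(\eta_i-\eta_j). \tag{6}$$
On the open set $\{s_i<\max_l s_l-1\}$, the function $\pi_i$ vanishes, and therefore so does every $w_{ij}$.

*Step 2: the Lyapunov function.* For $z\in\mathbb R^d$, put
$$k(z)=\sqrt{1+|z|^2},\qquad p(z)=\nabla k(z)=z/k(z).$$
Then $|p|\le1$ and $k^{-3}I\le\nabla^2k\le I$. For $y\in\mathbb R^d$, write $k_i=k(X^i-y)$, $p_i=p(X^i-y)$, and
$$H_i=U^i-k_i,\qquad H=\Gamma(H_1,\dots,H_n).$$
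From now on $\pi_i$ and $w_{ij}$ are evaluated at $(H_1,\dots,H_n)$. By Step 1 and the inequality $k_i\ge1$,
$$H>0\ \text{ and }\ \pi_i+\sum_{j\ne i}w_{ij}>0\quad\Longrightarrow\quad H\le H_i+1\ \text{ and } i\text{ is active}. \tag{7}$$

Let $\Xi(s)=e^s-1-s-s^2/2$ for $s>0$, and $\Xi(s)=0$ otherwise. Then $\Xi\in C^2$ and
$$0\le\Xi(s)\le\Xi'(s)\le\Xi''(s)\le e^s\mathbf 1_{s>0},\qquad e^s\le C(1+\Xi(s)).$$
Define
$$\Phi=\int_{\mathbb R^d}\Xi(H)\,dy,\qquad \mathcal I=\int_{\{H>0\}}e^H\sum_i\pi_ik_i^6\,dy .$$
The integrand of $\Phi$ vanishes unless $|X^i-y|<U^i$ for some $i$. So $\Phi$ is a $C^2$ function of $(X^i,U^i)_{i\le n}$ and can be differentiated under the integral. Also $\Phi_0=0$.

*Step 3: Itô's formula.* Since $k$ is convex and $|p|\le1$, the drift of $H_i$ is at most $a_i+|b_i|$. Its martingale part is $\xi_i\cdot dW$, where $\xi_i=\gamma_i-\sigma_i^{\mathsf T}p_i$. For active $i,j$,
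$$|\xi_i|\le7,\qquad |\xi_i-\xi_j|\le14|X^i-X^j|.$$
By (7), only active indices contribute. Using (6), the drift of $\Phi$ before $\tau$ is at most
$$\int\Xi'(H)\Big[a_*+\frac12\sum_{i<j}w_{ij}|\xi_i-\xi_j|^2\Big]dy+\frac12\int\Xi''(H)\Big|\sum_i\pi_i\xi_i\Big|^2dy .$$
Therefore
$$\operatorname{drift}\Phi\le\min(a_*,0)\,\Phi+C\mathcal I+C\mathcal J,\qquad \mathcal J:=\int\Xi'(H)\sum_{i<j}w_{ij}|X^i-X^j|^2\,dy. \tag{8}$$

*Step 4: $\mathcal J\le C\mathcal I$.* Let $F(z)=k(z)^6p(z)$ and $F_i=F(X^i-y)$. We have $|F|\le k^6$ and $\operatorname{div}F\le(d+5)k^6$.

By convexity, $k\le\max(k_i,k_j)$ on the segment from $X^i-y$ to $X^j-y$. The lower bound on $\nabla^2k$ then gives
$$|p_i-p_j|\ge|X^i-X^j|/\max(k_i,k_j)^3.$$
Since $|p|$ is an increasing function of $k$,
$$\begin{aligned}(F_i-F_j)\cdot(p_i-p_j)&=\tfrac12(k_i^6+k_j^6)|p_i-p_j|^2+\tfrac12(k_i^6-k_j^6)(|p_i|^2-|p_j|^2)\\&\ge\tfrac12|X^i-X^j|^2.\end{aligned} \tag{9}$$

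The vector field $y\mapsto\Xi'(H)\sum_i\pi_iF_i$ is $C^1$ with compact support, so its divergence has integral zero. Using $\nabla_yH_i=p_i$ and (6), this says
$$\begin{aligned}&\int\Xi'(H)\sum_{i<j}w_{ij}(F_i-F_j)\cdot(p_i-p_j)\,dy\\&\qquad=\int\Xi'(H)\sum_i\pi_i(\operatorname{div}F)(X^i-y)\,dy-\int\Xi''(H)\Big(\sum_i\pi_ip_i\Big)\cdot\Big(\sum_i\pi_iF_i\Big)dy .\end{aligned}$$
The left side is at least $\mathcal J/2$ by (9). The right side is at most $(d+6)\mathcal I$.

*Step 5: $\mathcal I\le C(\Phi+\lambda^d)$.* Partition $\mathbb R^d$ into unit cubes. At most $C\lambda^d$ cubes contain an active point. For each such cube $Q$, let $u_Q=\max\{U^i:X^i\in Q\}$. By (7) and $\sum_i\pi_i=1$,
$$\mathcal I\le e\int\max_{i\text{ active}}e^{U^i-k_i}k_i^6\,dy\le e\sum_Qe^{u_Q}\int\sup_{x\in Q}\,(k^6e^{-k})(x-y)\,dy\le C\sum_Qe^{u_Q}.$$
For $y\in Q$ we have $H\ge u_Q-\sqrt{1+d}-1$. Hence $e^{u_Q}\le C\int_Q(1+\Xi(H))\,dy$. Summing over $Q$ proves the claim.

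*Step 6: conclusion.* By (8) and Steps 4 and 5,
$$\operatorname{drift}\Phi\le(\min(a_*,0)+C_1)\Phi+C_1\lambda^d .$$
Localization, Gronwall's lemma and Fatou's lemma give $\mathbb E\Phi_{T\wedge\tau}\le C_1\lambda^dTe^{C_1T}$. The exponential is absent if $a_*\le-C_1$.

At time $\tau$, some $U^i$ equals $\lambda$. On the unit ball around $X^i$ we then have $H\ge\lambda-\sqrt2-1>1/2$. Thus $\Phi_\tau\ge ce^\lambda$, and Markov's inequality finishes the proof. ∎

## 3. Existence of global flows

**Proposition 6.** Suppose that (2) holds on $\Sigma_R$. Start finitely many solutions of (1) in $\{|x|\le R\}$, and let $\tau$ be the first time one of them reaches radius $2R$. Then, for all $t>0$,
$$\mathbb P(\tau\le t)\le C\,tv/R. \tag{10}$$
If (1) is complete and $|b_{\rm rad}|\le V$ on $\Sigma_R$, the same bound holds for solutions started in $\{|x|\ge2R\}$, with $\tau$ the first time one of them reaches radius $R$.

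**Proof.** Denote the solutions by $x_i(t)$. Choose a smooth function $g$ with $g(x)=|x|$ for $|x|\ge R/2$ and $g\le R$ on $\{|x|\le R\}$. We apply Lemma 5, with Brownian motion $h^{-1/2}W_{ht}$, to
$$X^i_t=\frac{x_i(ht)}{\ell},\qquad U^i_t=\frac{3\,(g(x_i(ht))-R)}{\delta},\qquad \lambda=\frac{3R}{\delta}\ge3.$$

We check its hypotheses using (5). Before the crossing, active points lie in $\Sigma_R$, so $|X^i|\le2R/\ell\le\lambda$. For active points,
$$\sigma_i=\frac{\sqrt h}{\ell}\,\sigma(x_i),\qquad \gamma_i=\frac3S\,\sigma(x_i)^{\mathsf T}\frac{x_i}{|x_i|}.$$
Thus $|\sigma_i|\le1$, $|\gamma_i|\le3$ and $|\sigma_i-\sigma_j|\le|X^i-X^j|$. The map $x\mapsto x/|x|$ is $1/R$-Lipschitz on $\Sigma_R$, so
$$|\gamma_i-\gamma_j|\le\frac3S\Big(L+\frac SR\Big)\ell\,|X^i-X^j|\le6|X^i-X^j|.$$

The drift of $|x_i|$ lies between $b_{\rm rad}$ and $b_{\rm rad}+S^2/(2R)$, and $S^2/R\le SL\le v$. Hence
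$$a_i+|b_i|\le\frac{3b_{\rm rad}}v+\frac32+\frac h\ell\big(|b_{\rm rad}|+M\big)\le\frac{3b_{\rm rad}+|b_{\rm rad}|}{v}+\frac52\le7. \tag{11}$$

Apply Lemma 5 with $T=t/h$, and note that $T/\lambda=tv/(3R)$. If $C_1T\le\lambda/2$, it gives
$$\mathbb P(\tau\le t)\le C\lambda^de^{-\lambda/2}T\le CT/\lambda.$$
If $C_1T>\lambda/2$, then (10) is trivial after enlarging $C$.

For inward crossings, use $U^i_t=3(2R-g(x_i(ht)))/\delta$. The only change is that now $a_i\le-3b_{\rm rad}/v$, which gives $a_i+|b_i|\le5$. ∎

**Proof of Theorem 1.** By (10), the crossing time $\tau$ stochastically dominates a uniform variable on $[0,t_*]$, where $t_*=R/(Cv)$. So
$$\mathbb Ee^{-\mu\tau}\le\frac{1-e^{-\mu t_*}}{\mu t_*}\le\frac1{1+\mu t_*/2}.$$

Take finitely many initial points in $\{|x|\le R\}$. Let $\tau_j$ be the first time one of their trajectories reaches radius $R_j$. At that time all of them lie in $\{|x|\le R_j\}$. The strong Markov property of the joint motion gives
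$$\mathbb P(\tau_J\le T)\le e^{\mu T}\,\mathbb Ee^{-\mu\tau_J}\le e^{\mu T}\prod_{j<J}(1+c\mu R_j/v_j)^{-1}.$$
This bound does not depend on the finite set. Increase the set to a countable dense subset of the ball. Since $\varphi$ is continuous on its open domain, (3) follows.

Suppose that $\sum_jR_j/v_j=\infty$. Letting $J\to\infty$ shows that $Y_{R,T}<\infty$ a.s. The same holds with any $R_i$ in place of $R$. Exploding trajectories are unbounded, so (1) is strongly complete.

Under the two-sided bound on $b_{\rm rad}$, the same argument for inward crossings gives
$$\mathbb P\Big(\inf_{|x|\ge R_J}\ \inf_{t\le T}|\varphi_t(x)|<R_i\Big)\le e^T\prod_{i\le j<J}(1+cR_j/v_j)^{-1}.$$
The right side tends to $0$ as $J\to\infty$. Hence a.s. every $\varphi_t$ is proper, and so has closed image. It is also continuous and injective, hence open by invariance of domain. It is therefore a homeomorphism onto $\mathbb R^d$. ∎

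**Sufficiency in Theorem 2.** The function $v$ is moderate, so (4) is equivalent to $\sum_j2^j/v(2^j)=\infty$. Apply Theorem 1. ∎

**Proof of Corollary 4.** (a) For $R\ge1$ we can take $V_j=M_j=S_j=C'R_j$ and $L_j=C'$, where $C'$ depends only on $C_0$, $|\sigma(0)|$ and $\operatorname{Lip}\sigma$. Then $R_j/v_j$ is a positive constant, so Theorem 1 gives a flow of homeomorphisms. Choose $\mu$ so that each factor in the product (3) equals $2^{-p-1}$. Summing the resulting tail bounds gives the moment estimate.

(b) The Itô drift is $C^1$ and of size $O(V+SL)$. The bound on $D\sigma$, together with $L\ge S/r$, gives the last inequality of (2) up to a constant. The speed is therefore $O(V+SL)$, and Theorem 1 applies. ∎

**Proof of Theorem 3(a).** By (11), we may take $a_*=5/2-2C_d$. This is at most $-C_1$ if $C_d$ is large. Lemma 5 and the passage to a dense set give, for large $R$,
$$\mathbb P(Y_{R,T}>2R)\le C\lambda^de^{-\lambda}\,T/h(R),\qquad \lambda=3Rv(R)/S(R)^2 .$$
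The moderate function $1/h$ grows at most polynomially, while $\lambda/\log R\to\infty$. So the right side tends to zero as $R\to\infty$. This proves strong completeness. ∎

## 4. Explosion when the integral converges

Assume now that (4) fails. Since $v$ is moderate, $v(r)/r\to\infty$. If $V=O(r)$, we may therefore set $V=0$ without affecting convergence, and we do so. Constants in this section may depend on $V,M,S,L$.

### 4.1 The equation

We first make two reductions.

*We may assume that $\delta(r)/r\to0$.* This is automatic if $S=1$, and also under the hypothesis of Theorem 3. In the remaining cases, choose positive integers $j_1<j_2<\cdots$ with $\int_{2^{j_n}}^\infty dr/v\le4^{-n}$. Multiply $S$ by $2^{-n}$ on $[2^{j_n},2^{j_{n+1}})$. This shrinks the class, keeps $S$ moderate and the integral finite, and gives $\delta/r\le\ell/r\to0$.

*We may assume that each of $V,M,S,L$ is smooth and satisfies $|f'|\le Cf/r$.* A moderate function is either identically zero or everywhere positive. In the second case, mollifying $u\mapsto\log f(e^u)$ gives a comparable function with the stated property. The functions $v,\ell,\delta,h$ inherit it.

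We work first in the plane, with polar coordinates $(r,\theta)$. Put $\mathbf e(\theta)=(\cos\theta,\sin\theta)$, $\mathbf e^\perp(\theta)=(-\sin\theta,\cos\theta)$, and
$$\psi(r)=\int_1^r\frac{ds}{\delta(s)},\qquad \chi(r)=\int_1^r\frac{ds}{\ell(s)},\qquad n_j=\Big\lceil \frac{2^j}{\ell(2^j)}\Big\rceil .$$
Choose $\eta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\eta(s-j)^2=1$. For $r\ge1$, define
$$\Theta(r,\theta)=\Big(\sum_{j\text{ even}}\eta(\log_2r-j)\,\mathbf e(n_j\theta),\ \sum_{j\text{ odd}}\eta(\log_2r-j)\,\mathbf e(n_j\theta)\Big)\in\mathbb R^4 .$$
Each sum has at most one nonzero term. Hence $|\Theta|=1$, $|\partial_r\Theta|\le C/r$ and $|\partial_\theta\Theta|\le Cr/\ell$.

Let $B$ and $B'$ be independent Brownian motions in $\mathbb R^4$ and $\mathbb R^2$. For a parameter $\kappa\ge0$, consider
$$dX=\big[(V-\kappa v)\,dt+S\,\Theta\cdot dB\big]\,\mathbf e(\theta)+\big[M\sin\psi\,dt+S\,\mathbf e(\chi)\cdot dB'\big]\,\mathbf e^\perp(\theta). \tag{12}$$
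Multiply the coefficients by a smooth radial cutoff with values in $[0,1]$, equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. Then $|\sigma|\le CS$ and $|D\sigma|\le C(S/r+S/\ell)\le CL$. Any two points $x,y$ of a shell can be joined inside it by a path of length at most $C|x-y|$. So the equation belongs to $\mathcal C(V,M,S,L)$.

For $r\ge3$, Itô's formula gives
$$dr=\Big(V-\kappa v+\frac{S^2}{2r}\Big)dt+S\,\Theta\cdot dB,\qquad d\theta=\frac Mr\sin\psi\,dt+\frac Sr\,\mathbf e(\chi)\cdot dB'. \tag{13}$$

In the *additive case*, where $S=1$ and $L=1/r$, keep the same drift and replace the noise by $dW$ on all of $\mathbb R^2$. Then (13) holds with $\Theta\cdot dB$ replaced by $\mathbf e(\theta)\cdot dW$, and $\mathbf e(\chi)\cdot dB'$ replaced by $\mathbf e^\perp(\theta)\cdot dW$. We treat the two cases together.

### 4.2 The leader of two points gains ground

Let
$$\mathcal T(r)=\int_r^\infty\frac{ds}{v(s)}.$$
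This function decreases to zero.

A *step from radius $R$* is the following experiment. Start two solutions with radii
$$r_1(0)=R,\qquad R-2\delta(R)\le r_2(0)\le R-\delta(R),$$
and arbitrary angles. Stop at time $h(R)$, or earlier if some $|r_i-R|$ reaches $\sqrt{R\delta(R)}$. Let $R'$ be the larger of the two radii at that moment. We only use $R\ge8$ so large that $3\delta(R)\le\sqrt{R\delta(R)}\le R/2$.

**Lemma 7.** There are $c_0>0$ and $\bar R$ such that, for every $\kappa\in[0,c_0]$ and every step from a radius $R\ge\bar R$,
$$\mathbb E\,\mathcal T(R')\le\mathcal T(R)-c_0\,h(R).$$

**Proof.** Otherwise there is a sequence of steps with $R\to\infty$, $\kappa\to0$ and
$$\limsup\frac{\mathcal T(R)-\mathbb E\mathcal T(R')}{h(R)}\le0. \tag{14}$$

*The scaling limit.* Lift the angles continuously to $\mathbb R$. With $\delta,\ell,h$ evaluated at $R$, put
$$\rho_i(t)=\frac{r_i(ht)-R}{\delta},\qquad \phi_i(t)=\frac R\ell\big(\theta_i(ht)-\theta_i(0)\big),\qquad i=1,2.$$
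Pass to a subsequence along which, at radius $R$,
$$V/v\to\alpha,\qquad SL/v\to\beta,\qquad \sqrt{SLM}/v\to\gamma,\qquad \rho_2(0)\to-a\in[-2,-1].$$
Then $\alpha,\beta,\gamma\ge0$ and $\alpha+\beta+\gamma=1$. We may also assume that $\psi(R)\to\psi_0$ and $\chi(R)\to\chi_0$ modulo $2\pi$.

When $|j-\log_2R|\le1$, the ratio $n_j\ell/R$ is bounded above and away from zero. So, along a further subsequence, $\Theta(R+\delta\rho,\ \theta_i(0)+\ell\phi/R)$ converges locally uniformly in $(\rho,\phi)$ to
$$\Theta_i(\phi)=\big(u\,\mathbf e(\omega_i+q\phi),\ u'\,\mathbf e(\omega_i'+q'\phi)\big),$$
for some constants with $u^2+u'^2=1$ and $q,q'>0$.

In the window $|r-R|\le\sqrt{R\delta}$, each of $V,M,S,v,\ell,\delta$ equals its value at $R$ times $1+o(1)$, uniformly. The term $S^2/(2r)$ in (13) contributes only $O(\delta/R)$ to the drift of $\rho_i$. By (5) and (13), the rescaled coefficients are uniformly bounded in the window and converge locally uniformly to those of
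$$\begin{aligned}d\rho_i&=\alpha\,dt+\Theta_i(\phi_i)\cdot dB,\\ d\phi_i&=\gamma^2\sin(\psi_0+\rho_i)\,dt+\beta\,\mathbf e(\chi_0+\beta\rho_i)\cdot dB',\end{aligned} \tag{15}$$
with $\rho_1(0)=\phi_1(0)=\phi_2(0)=0$ and $\rho_2(0)=-a$. In the additive case $\ell=R$, so the rescaled angular noise tends to zero. The limit is again (15), with $\beta=0$ and $u=q=1$.

The coefficients of (15) are bounded and Lipschitz, and the rescaled windows exhaust the state space. Drive all the rescaled systems by the same Brownian motions. Gronwall's lemma then shows that the stopped solutions converge to the solution of (15) in $L^2$, uniformly on $[0,1]$.

Since $vh=\delta$, we have $(\mathcal T(R)-\mathcal T(R'))/h=(1+o(1))(R'-R)/\delta$, with a uniform $o(1)$. The quotient in (14) therefore converges to
$$\mathbb E\max(\rho_1(1),\rho_2(1))=\alpha+\mathbb E\,(\rho_2(1)-\rho_1(1))^+,$$
computed for (15). We show that this is positive, which contradicts (14). We may assume that $\alpha=0$.

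*The two radial noises cannot always agree.* Suppose that $\Theta_1(\phi_1(t))=\Theta_2(\phi_2(t))$ a.s. for every $t<1$. Then $\rho_2=\rho_1-a$ on $[0,1]$. Also, the continuous process $\phi_1-\phi_2$ takes values in a discrete set, so it is identically zero.

Its quadratic variation is $\beta^2|\mathbf e(\beta a)-\mathbf e(0)|^2\,t$. Since $0\le\beta a\le2$, this forces $\beta=0$, and hence $\gamma=1$. The drift of $\phi_1-\phi_2$ is then
$$2\sin(a/2)\cos(\psi_0+\rho_1-a/2).$$
This cannot vanish identically, because $\rho_1$ is a Brownian motion. We have reached a contradiction. So for some $t_0<1$, the vector
$$\Delta=\Theta_2(\phi_2(t_0))-\Theta_1(\phi_1(t_0))$$
is nonzero with positive probability.

*Overtaking.* The Itô and Stratonovich forms of (15) coincide. Indeed, $B$ moves only the $\rho_i$, with coefficients depending only on the $\phi_i$, and the reverse is true of $B'$. The coefficients are smooth and bounded, with bounded derivatives. By the support theorem [SV], every path obtained by replacing $(B,B')$ with a piecewise linear control lies in the support of the law of the solution.

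Start at time $t_0$ from any state with $\Delta\neq0$. Take $\dot B'=0$ throughout. Take $\dot B=N\Delta/\varepsilon$ for a time $\varepsilon$, and $\dot B=0$ afterwards. Along this path $|\dot\phi_i|\le1$. Hence $\rho_2-\rho_1$ increases by $N(|\Delta|^2+O(\varepsilon))$ and then stays constant. For small $\varepsilon$ and large $N$, it is positive at time $1$.

The support theorem and the Markov property at $t_0$ now give $\mathbb P(\rho_2(1)>\rho_1(1))>0$. ∎

### 4.3 Iteration

Fix $\kappa\in[0,c_0]$ and $R_*\ge\bar R$. Let $\Lambda$ be the segment from $0$ to $(R_*,0)$. Fix an enumeration of a countable dense subset $D\subset\Lambda$ containing its endpoints.

Set $t_0=0$ and $x_0=(R_*,0)$. Given $t_n$ and $x_n\in D$, put $R_n=|\varphi_{t_n}(x_n)|$. Suppose that $R_n\ge\bar R$, and that some $y\in D$ satisfies
$$\zeta(y)>t_n,\qquad R_n-2\delta(R_n)<|\varphi_{t_n}(y)|<R_n-\delta(R_n). \tag{16}$$
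Take the first such $y$, and run a step with the trajectories of $x_n$ and $y$. Let $t_{n+1}$ be the time at which it ends. Let $x_{n+1}\in\{x_n,y\}$ label the trajectory with the larger radius at that time, keeping $x_n$ in a tie. If $R_n<\bar R$ or no such $y$ exists, stop.

Let $\nu\le\infty$ be the number of steps, and set $t_\infty=\lim t_n$ when $\nu=\infty$.

All choices are adapted and made from a countable set, so the strong Markov property of the two-point motion applies. By Lemma 7 and the bound $t_{n+1}-t_n\le h(R_n)$, the sequence
$$\mathcal T(R_{n\wedge\nu})+c_0\,t_{n\wedge\nu}$$
is a nonnegative supermartingale. Consequently,
$$\mathbb E\,t_\nu\le\frac{\mathcal T(R_*)}{c_0},\qquad \mathbb P(R_n<\bar R\text{ for some }n)\le\frac{\mathcal T(R_*)}{\mathcal T(\bar R)}. \tag{17}$$

For $\varepsilon>0$, let $G_\varepsilon$ be the event that $\zeta(x)>\varepsilon$ for all $x$ and $|\varphi_t(0)|\le1$ for all $t\le\varepsilon$. We claim that on $G_\varepsilon$, either $t_\nu>\varepsilon$ or some $R_n<\bar R$.

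Suppose that neither occurs. At each stage, $|\varphi_{t_n}|$ is continuous on $\Lambda$. It is at most $1$ at the origin and equals $R_n$ at $x_n$. So some $y\in D$ satisfies (16), and therefore $\nu=\infty$.

On the other hand, $\varphi$ is bounded and uniformly continuous on $[0,\varepsilon]\times\Lambda$. The radii $R_n$ thus stay in a compact interval. Each step either lasts for time $h(R_n)$ or moves a trajectory by at least $\delta(R_n)$. The durations of the steps are therefore bounded away from zero. This contradicts $t_\infty\le\varepsilon$ and proves the claim.

By (17),
$$\mathbb P(G_\varepsilon)\le\mathcal T(R_*)\Big(\frac1{c_0\varepsilon}+\frac1{\mathcal T(\bar R)}\Big).$$
Letting $R_*\to\infty$ gives $\mathbb P(G_\varepsilon)=0$. If $\inf_x\zeta(x)>0$, then $G_{1/n}$ occurs for all large $n$. Hence $\inf_x\zeta(x)=0$ almost surely.

### 4.4 End of the proofs of Theorems 2 and 3

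Take $\kappa=0$ for Theorem 2 and $\kappa=c_0$ for Theorem 3(b). This gives the planar examples.

*Higher dimensions.* For $d>2$, write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{d-2}$. Use the radial drift $(V-\kappa v)(|x|)\,x/|x|$, cut off near the origin as before. Add the planar tangential drift and the planar noise, acting on $x'$ and multiplied by $\omega(|x''|^2/|x'|^2)$. Here $\omega$ is smooth, $\omega(0)=1$, and $\omega=0$ on $[1,\infty)$.

The added terms are smooth because they vanish for $|x'|\le2$. On their support $|x'|\le|x|\le\sqrt2|x'|$. The added drift is orthogonal to $x$, and the factor $\omega$ contributes $O(S/r)=O(L)$ to $|D\sigma|$. So the equation lies in $\mathcal C(V,M,S,L)$. The plane $x''=0$ is invariant and carries the exploding flow.

For additive noise with $V=\kappa=0$ and $M$ nondecreasing, take instead the product of the planar equation with a Brownian motion in $\mathbb R^{d-2}$. Its drift is tangential and of size $O(M(|x|))$.

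*Completeness when $V=0$.* In each example, the diffusion matrix of the planar component $X'$ is a multiple of the identity, and its radial drift is nonpositive. Since $\log|x'|$ is harmonic, $\log|X'|$ is a continuous local supermartingale away from the origin. Its local martingale part is a time-changed Brownian motion, so it cannot tend to $+\infty$. The component $X''$, when present, either has nonincreasing norm or is a Brownian motion. Thus the solution from each fixed initial point a.s. does not explode. ∎
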